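\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\E{{\mathbb E}}
\def\one{{\bf 1}}
\def\eps{\varepsilon}
\def\td{\operatorname{td}}
\def\rk{\operatorname{rk}}

\begin{document}
\title{The non-isotropic Erd\H os distance problem\\ for $\ell_p$ and polynomial norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $g_K(n)$ be the least number of distinct distances determined by $n$ points of $\R^d$ in the norm with unit ball $K$. We show that if $K$ is the $\ell_p$ ball, then for all but countably many $p>1$ the quantity $g_K(n)$ has order $n$ in every dimension, and equals $(\frac12+o(1))n$ in the plane. For these planar norms the square lattice is therefore asymptotically optimal.

For integer $p\ge2$, and for every strictly convex planar norm some power of which is piecewise polynomial, we prove the Erd\H os distance conjecture in the form $g_K(n)\ge n\exp(-C(\log n)^{2/3})$. The best earlier exponents in the plane were $5/6$ for general $p$ and $6/7-\eps$ for integer $p$.
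\end{abstract}

\noindent{\bf Keywords:} Distinct distances, convex bodies, transcendence, heights\\
{\bf AMS subject classification} 52C10, 11J81, 11G50

\subsection*{1. Introduction}
Let $K\subset\R^d$ be a strictly convex symmetric body and $|\cdot|_K$ its norm. For a finite set $A$ write
\[
\Delta_K(x,A)=\{|x-y|_K:\,y\in A\},\qquad \Delta_K(A)=\bigcup_{x\in A}\Delta_K(x,A),
\]
and let $g_K(n)$ be the minimum of $\#\Delta_K(A)$ over sets of $n$ points. The Erd\H os distance conjecture (\cite{Er}), up to $\eps$ in the exponent, is the estimate
\begin{equation}\label{conj}
g_K(n)\ge c_\eps n^{\frac2d-\eps},\qquad d\ge2.
\end{equation}
For the Euclidean ball it is now known, by Guth and Katz (\cite{GK}) for $d=2$, Tidor, Yu and Zakharov (\cite{TYZ}) for $d=3$, and OpenAI (\cite{O1}) for all $d\ge3$. See \cite{O2} for the pinned version in the plane and \cite{O3} for Falconer's continuous analogue.

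Iosevich and Rudnev (\cite{IR}) were motivated by (\ref{conj}) for homogeneous sets and bodies $K$ whose boundary is $C^r$ and has non-vanishing curvature. They proved it for lattices when $d\ge3$, and noted that their method gives nothing in the plane. For arbitrary sets, progress beyond the Euclidean case has been slow. In the plane, Garibaldi (\cite{Ga}) obtained the exponent $4/5$ for the $\ell_p$ norms. This was raised to $6/7-\eps$ for integer $p$ in \cite{Po}. Recently MacArthur and Sheffer (\cite{MS}) reached $5/6$ for all $p>1$ and $6/7-\eps$ for smooth semi-algebraic norms, and asked for the value of $g_K(n)$ for any one $\ell_p$ norm with $1<p<\infty$. Alon, Buci\'c and Sauermann (\cite{ABS}) showed that $g_K(n)=n-o(n)$ for a Baire generic $K$, but this gives no information on a prescribed family of norms.

An arithmetic progression shows that $g_K(n)\le n$ for every $K$. The $\ell_p$ length of a planar vector $u$ depends only on the unordered pair $|u_1|,|u_2|$, so a square piece of ${\mathbb Z}^2$ with $n$ points has at most $(\frac12+o(1))n$ distances in $\ell_p$. Our first theorem says that these examples are the truth.

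\begin{theorem}\label{t1}
There is a countable set $E$ such that the following holds when $K$ is the $\ell_p$ ball and $p\in(1,\infty)\setminus E$.

{\rm(i)} Every set $A\subset\R^d$ of $n$ points contains a point $x$ with $\#\Delta_K(x,A)\ge c_dn$.

{\rm(ii)} If $d=2$, then $g_K(n)=(\frac12+o(1))n$.
\end{theorem}

Part (i) passes to subspaces, hence to the norms $(\sum_{j\le N}|\lambda_j(u)|^p)^{1/p}$ with $\lambda_j$ linear. If $p>r\ge2$, $N\ge2d-1$ and any $d$ of the $\lambda_j$ are independent, the unit sphere is $C^r$ with non-vanishing curvature. Such bodies are dense among all symmetric convex bodies, and they satisfy (\ref{conj}) with $n$ in place of $n^{2/d-\eps}$.

The set $E$ contains the integers, which need a different method. Call a planar body $K$ {\em piecewise polynomial} if the plane is a finite union of closed sectors, on each of which some positive integer power of $|u|_K$ is a homogeneous polynomial. Examples are the $\ell_p$ balls with integer $p$, and all convex bodies $\{F\le1\}$ with $F$ a positive definite binary form.

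\begin{theorem}\label{t2}
Let $K\subset\R^2$ be strictly convex and piecewise polynomial. Every set $A\subset\R^2$ of $n\ge2$ points contains a point $x$ with
\[
\#\Delta_K(x,A)\ge n\exp\left(-C_K(\log n)^{2/3}\right).
\]
\end{theorem}

These norms do not in general have a continuous group of rotations, so the framework of \cite{GK} is unavailable. Both proofs are arithmetic.
\begin{itemize}
\item For Theorem \ref{t1}, an equality of two distances is a linear relation among $p$-th powers. By a theorem of Bays, Kirby and Wilkie, the multiplicative rank of the numbers involved is at most a constant times their transcendence degree. We show that the slopes of a dense graph have much larger rank, unless the degree is bounded. Counting transcendence degree for a generic norm is in the spirit of \cite{ABS}, and comparing it with multiplicative rank follows Zilber (\cite{Zi}).
\item For Theorem \ref{t2}, we split the polynomial into linear factors and use the product formula to find a much smaller subset with almost equally rich circles. The strategy of playing the product formula against a variance estimate over cells is, as far as we know, due to \cite{O2} in the Euclidean case, and we claim no novelty for it. What we add is Lemmas \ref{rigid} and \ref{tail}, which apply to forms of any degree, and a two-sided iteration.
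\end{itemize}
We do not prove (\ref{conj}) for every strictly convex $K$. In particular, the non-integer exponents in $E$, such as $3/2$ and $\sqrt2$, remain open.

We write $a\lesssim b$ if $a\le Cb$, where the dependence of $C$ is specified in each section.

\subsection*{2. Relations among powers}
Let $\td$ denote transcendence degree over $\Q$. We quote two results.

First, by \cite[Theorem 1.1]{BKW}, there is a countable set $E$ (the exponentially algebraic numbers) such that for $p\notin E$ and every finitely generated multiplicative group $\Gamma\subset\R_{>0}$,
\begin{equation}\label{bkw}
\td\Q(\Gamma,\Gamma^p)\ge\rk\Gamma,\qquad\mbox{where }\Gamma^p=\{\gamma^p:\gamma\in\Gamma\}.
\end{equation}
Second, by \cite{ESS}, the equation $\pm z_1\pm\dots\pm z_s=1$ has at most $C(r,s)$ solutions with no vanishing subsum in any subgroup of $\C^*$ of rank at most $r$.

Fix $p>1$ outside $E$. In this section constants depend only on $d$. A {\em relation} is an identity $\sum_{l=1}^s\pm a_l^p=0$, with all $a_l>0$ and $s\le2d$, in which no non-empty proper subsum vanishes. Its {\em ratios} are the numbers $a_l/a_{l'}$.

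\begin{lemma}\label{rel}
Suppose the ratios of a finite family of relations lie in a field of transcendence degree $\tau$. Then they generate a group $\Gamma$ of rank at most $2d\tau$, and the number of distinct ratios is at most $C(d,\tau)$.
\end{lemma}
{\bf Proof} Choose relations one at a time, each raising the rank of the group generated by the ratios so far, until that rank is $\rk\Gamma$. Let $\{1\}=\Gamma_0\subset\dots\subset\Gamma_J$ be the resulting groups. Then $\rk\Gamma\le2dJ$.

At step $j$, take a basis $\gamma_1,\dots,\gamma_e$ of $\Gamma_j$ modulo the elements having a power in $\Gamma_{j-1}$. Divided by its first term, the new relation is a Laurent polynomial equation in $\gamma_1^p,\dots,\gamma_e^p$, with coefficients algebraic over $\Q(\Gamma_{j-1}^p)$. At least two monomials occur. Each coefficient therefore comes from a proper subsum and is non-zero. Thus the transcendence degree of $\Q(\Gamma_j^p)$ exceeds that of $\Q(\Gamma_{j-1}^p)$ by at most $e-1$.

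Summing, $\td\Q(\Gamma_J^p)\le\rk\Gamma-J$, and (\ref{bkw}) gives $J\le\tau$. The last assertion follows from \cite{ESS}, applied to $\Gamma^p$. $\Box$

\medskip
Say that points of $\C^2$ are {\em in general position} if their first coordinates are distinct, their second coordinates are distinct, and no four lie on the graph of a M\"obius transformation.

\begin{lemma}\label{slopes}
Let $L\subset\C$ be an algebraically closed field and let $x^1,\dots,x^M\in L^2$ be in general position. Let $y\in\C^2\setminus L^2$ differ from each of them in both coordinates. Then the slopes
$\sigma_\mu=(y_2-x_2^\mu)/(y_1-x_1^\mu)$ generate a subgroup of $\C^*/L^*$ of rank at least $(M-5)/2$.
\end{lemma}
{\bf Proof} If $y_1$ is transcendental over $L(y_2)$, or vice versa, the slopes are independent by unique factorisation. Otherwise $y_1,y_2$ are non-constant functions on the smooth projective curve with function field $L(y)$. Let $D_\mu$ be the divisor of zeros of $y_2-x_2^\mu$ minus that of $y_1-x_1^\mu$. The divisor of $\sigma_\mu$ is $D_\mu+D$, with $D$ independent of $\mu$.

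If $D_\mu=D_\nu=0$ with $\mu\ne\nu$, then for some $c\in L^*$
\[
\frac{y_2-x_2^\mu}{y_2-x_2^\nu}=c\,\frac{y_1-x_1^\mu}{y_1-x_1^\nu}.
\]
So $y_2=f(y_1)$ for a M\"obius transformation $f$ over $L$ whose graph contains $x^\mu$ and $x^\nu$. Since $y$ determines $f$, at most three $D_\mu$ vanish. Each point of the curve is in the support of at most two $D_\mu$, so a greedy choice gives $(M-3)/2$ independent ones. Adding $D$ lowers the rank by at most one. $\Box$

\medskip
For $I\subset\{1,\dots,d\}$ put $T_I(x,y)=\sum_{i\in I}|x_i-y_i|^p$, and let $T$ be the full sum. The next statement says that the distance usually determines its summands.

\begin{proposition}\label{split}
Let $A\subset\R^d$ have $n$ points, with $n$ large. There are a set $P\subset A$, a graph on $P$ with $\gtrsim n^2$ edges, and a partition into blocks of the coordinates that are non-constant on $P$, such that:

{\rm(a)} the ends of each edge differ in all these coordinates;

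{\rm(b)} for each block $I$, the value of $T$ on an edge determines that of $T_I$;

{\rm(c)} coordinates in the same block are M\"obius functions of one another on $P$.
\end{proposition}
{\bf Proof} {\bf 1.} Let $\eps=\eps(d)$ be small. If a non-constant coordinate takes one value on more than a proportion $\eps$ of the set, pass to that subset. Do the same if two non-constant coordinates satisfy a M\"obius equation $x_j=f(x_i)$ on more than a proportion $\eps$, but satisfy none on the whole set. After at most $d^2$ steps we have a set $P$ of $N\ge\eps^{d^2}n$ points where neither happens. Discard the constant coordinates, and write $i\sim j$ if $x_j$ is a M\"obius function of $x_i$ on $P$. This is an equivalence relation.

\medskip
{\bf 2.} Suppose a graph with at least $\theta N^2$ edges and a partition satisfy (a) and (b). This holds initially with one block and $\theta=1/4$. Suppose some block $I$ contains inequivalent coordinates. Call a value $t$ {\em split} if there is a number $s$ such that every edge with $T=t$ has $T_{I'}=s$ for some non-empty $I'\subsetneq I$, which may depend on the edge.

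Apply the following two operations to the current graph for as long as they remove edges: set aside all edges belonging to a split value; delete all edges at a vertex of degree less than $\theta N/2$. We show in step 3 that no edges remain. Then at least $\theta N^2/2$ edges have been set aside, and a proportion at least $2^{-d}$ of them share the same $I'$. These edges satisfy (b) with $I$ replaced by $I'$ and $I\setminus I'$. After at most $d$ such refinements we obtain (c). Throughout, $\theta$ is bounded below independently of $\eps$.

\medskip
{\bf 3.} Suppose a non-empty graph $G$ remains, with no split values and all non-zero degrees at least $\theta N/2$. For all edges $e,e'$ with $T(e)=T(e')$, decompose the identity $T_I(e)-T_I(e')=0$ into relations. Let $\Gamma$ be generated by all their ratios.

Take an edge $e$ with difference vector $u$. Join $i,j\in I$ if the terms $|u_i|^p$ and $|u_j|^p$ occur in one of these relations together. This graph on $I$ is connected. Indeed, if $I_0$ were a proper component, then for each $e'$ the relations involving $I_0$ would add up to $T_{I_0}(e)=T_{I'}(e')$. Here $I'$ is non-empty and proper by positivity, so $T(e)$ would be split. Hence
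\begin{equation}\label{prod}
|u_j/u_i|\mbox{ is a product of at most $d$ ratios, for all }i,j\in I.
\end{equation}

Among the numbers $y_i$, with $i\in I$ and $y$ a non-isolated vertex, choose a transcendence basis, of size $\tau$. To each basis element $y_i$ attach some $j\in I$ with $j\not\sim i$. Put $M=32d+5$ and pick $M'$ independent random points of $P$. Call $y_i$ {\em good} if $M$ of these points are neighbours of $y$ whose projections to the $(i,j)$-plane are in general position. By step 1, this has probability at least $1/2$ if $M'=M'(d)$ is large and then $\eps$ is small. Fix a choice for which half the basis is good.

Let $L$ be the algebraic closure of the field generated by the coordinates of the $M'$ points. While some good $y_i$ lies outside $L$, replace $L$ by the algebraic closure of $L(y_i,y_j)$. This takes at least $(\tau/2-dM')/2$ steps. By (\ref{prod}) and Lemma \ref{slopes}, each step raises the rank of $\Gamma\cap L$ by at least $16d$. Lemma \ref{rel} now gives
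\[
4d\tau-8d^2M'\le\rk\Gamma\le2d\tau,
\]
so $\tau\le4dM'$. By Lemma \ref{rel} and (\ref{prod}), the slopes $u_j/u_i$ take a number of values that is bounded independently of $\eps$. For $i\not\sim j$, the neighbours of a vertex thus project into boundedly many lines of finite non-zero slope in the $(i,j)$-plane. For small $\eps$ this contradicts step 1. $\Box$

\subsection*{3. Proof of Theorem \ref{t1}}
\subsubsection*{General dimension}
We may assume $n$ is large. Apply Proposition \ref{split} and take a vertex $x$ with $\gtrsim n$ neighbours $y$. Given a block $I$, fix $i\in I$ and put $w=1/(y_i-x_i)$. By (c), for $j\in I$ the number $1/(y_j-x_j)$ is a real M\"obius function of $w$ fixing $\infty$. Hence
\[
T_I(x,y)=\sum_{j\in I}|\alpha_jw+\beta_j|^{-p},\qquad\alpha_j\ne0.
\]
This function of $w$ is strictly convex on each of at most $d+1$ intervals, so it takes any value at most $2d+2$ times. By (b), at most $(2d+2)^d$ neighbours of $x$ lie at the same distance from it. This proves (i).

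\subsubsection*{Planar case}
The upper bound in (ii) was noted in the introduction. For the lower bound we use the Balog--Szemer\'edi--Gowers theorem, the Pl\"unnecke--Ruzsa inequality and Freiman's lemma (see \cite{TV}), together with two further results.
\begin{itemize}
\item (\cite{GS}) If $A\subset\R^2$ is not covered by fewer than $s$ parallel lines, and $\#A$ is large in terms of $s$, then $\#(A-A)\ge(4-2/s)\#A-2s$.
\item (\cite{CPS}) Let $Q\subset\R^3$ be definable in an o-minimal expansion of the real field, with finite fibres over each coordinate plane. Then either $Q$ contains $o(N^2)$ points of every product of three $N$-element sets, or on some open box meeting it, $Q$ is given by $\pi_1(z_1)+\pi_2(z_2)+\pi_3(z_3)=0$ with $\pi_i$ homeomorphisms between intervals.
\end{itemize}

{\bf 1.} We claim that $n$ points on a hyperbola $(x_1-\alpha)(x_2-\beta)=\kappa\ne0$ cannot determine $O(n)$ distances. After discarding half of them and applying a similarity of the norm, the points have the form $(a,1/a)$ with $a>0$. For $0<a<b$,
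\[
T=(b-a)^p\left(1+(ab)^{-p}\right),\qquad
-\frac{\partial_aT}{\partial_bT}=\frac ba\,R(a,b),\qquad R(a,b)=\frac{a(ab)^p+b}{b(ab)^p+a}.
\]
The graph of $T$ is definable in the o-minimal structure $\R_{\exp}$. If the claim fails, then locally $\pi_1(a)+\pi_2(b)+\pi_3(T)=0$. The monotone functions $\pi_i$ are differentiable almost everywhere, and the equation then makes them differentiable everywhere nearby. So $R$ is locally a function of $a$ times a function of $b$. By analyticity, $R(a,b)=R(a,1)R(1,b)$ for all $a,b>0$. Multiplying by $a$ and letting $a\to0$ gives $b=R(1,b)$, which is false for large $b$.

\medskip
{\bf 2.} Next, if $\#A=n$ and $\#\Delta_K(A)\le Cn$, then some $\gtrsim n$ points of $A$ have coordinates in a field of bounded transcendence degree. Here constants depend on $C$ and $p$. By Freiman's lemma it suffices to find $A'\subset A$ with $\#A'\gtrsim n$ and $\#(A'-A')\lesssim n$.

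Apply Proposition \ref{split}. If there is one block, then $P$ lies on a line by (c) and step 1, and we take $A'=P$. If there are two, the edges have $\lesssim n$ difference vectors by (b), and the Balog--Szemer\'edi--Gowers theorem supplies $A'$.

\medskip
{\bf 3.} Fix $\eta>0$ and suppose $\#\Delta_K(A)\le n$. By repeated use of step 2, we may discard at most $\eta n$ points and assume that the coordinates of $A$ lie in a field of transcendence degree $O_\eta(1)$.

Let $\mathcal G$ be the group of eight symmetries of the square. Suppose $u,u'\in A-A$ have equal norm, $u_1u_2\ne0$ and $u'\notin\mathcal Gu$. Then the non-zero terms of $|u_1|^p+|u_2|^p-|u_1'|^p-|u_2'|^p$ form a relation. By Lemma \ref{rel} there is a union $U$ of $O_\eta(1)$ lines through the origin such that
\begin{equation}\label{orbit}
u,u'\in A-A,\quad u\notin U,\quad|u|_K=|u'|_K\quad\Longrightarrow\quad u'\in\mathcal Gu.
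\end{equation}
In particular $\#(A-A)=O_\eta(n)$, and so $\#(A+A-A)=O_\eta(n)$. Take $s$ large in terms of $\eta$.

Suppose $A$ is not covered by fewer than $s$ parallel lines. Then each line contains at most $\#(A+A-A)/s$ points of $A-A$, so $U$ contains at most $\eta n$. By \cite{GS} and (\ref{orbit}),
\[
\#\Delta_K(A)\ge\tfrac18\left((4-2/s)\#A-2s-\eta n\right).
\]

Otherwise $A-A$ lies on at most $s^2$ translates of a line $l$ through the origin. Remove from $A-A$ the points of $U\setminus l$, and the points sent into $A-A$ by an element of $\mathcal G$ that does not preserve $l$. This removes $O_\eta(1)$ points out of at least $2\#A-1$. The stabiliser of $l$ has order at most four, so by (\ref{orbit}) at most four remaining vectors have the same norm. Hence $\#\Delta_K(A)\ge\frac12\#A-O_\eta(1)$.

As $\eta$ is arbitrary, (ii) follows. $\Box$

\subsection*{4. Rich configurations}
We turn to Theorem \ref{t2}. Let $F=\lambda_1\cdots\lambda_m$ be a product of non-zero linear forms on $\C^2$, not all proportional. From now on constants depend only on $m$.

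A {\em configuration} is a pair of finite non-empty sets $X,Y\subset\C^2$ with $F(x-y)\ne0$ on $X\times Y$. Each pair $(x,y)$ has two {\em fibres},
\[
B=\{z\in Y:F(x-z)=F(x-y)\},\qquad B^*=\{z\in X:F(z-y)=F(x-y)\}.
\]
The pair is {\em $k$-poor} if one of them has fewer than $k$ points. The configuration is {\em $(k,\eta)$-rich} if at most a proportion $\eta$ of its pairs are $k$-poor. It is {\em uniformly} $(k,\eta)$-rich if this holds among the pairs containing any given point of $X$ or $Y$.

\begin{theorem}\label{t3}
There are constants $0<c_1<1<C_1$ with the following property. If $(X,Y)$ is uniformly $(k,\eta)$-rich and $1/k\le\eta\le c_1$, then there is an $(\eta k,C_1\eta)$-rich configuration $X'\subset X$, $Y'\subset Y$ with $\#X'\le C_1\#X/k$.
\end{theorem}
This is proved in the next two sections. We first derive Theorem \ref{t2} from it.

\medskip\noindent
{\bf Proof of Theorem \ref{t2}} {\bf 1.} Divide $A$ into halves $X,Y$. Given a real linear form, we can cut both sets at their medians so that the form does not change sign on $X-Y$. Doing this for the lines bounding the sectors, we get $\#X,\#Y\ge c_Kn$ and $|x-y|_K^m=F(x-y)$ on $X\times Y$ for a single form $F$. By strict convexity its linear factors are not all proportional.

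\medskip
{\bf 2.} Every $(k,\eta)$-rich configuration contains a uniformly $(\eta k,12\eta)$-rich one. To see this, repeatedly delete a point of $X$ lying in more than $6\eta\#Y$ pairs that are currently $\eta k$-poor, or a point of $Y$ lying in more than $6\eta\#X$ of them. Here $\#X,\#Y$ are the original sizes.

An original fibre with at least $k$ points has fewer than $\eta k$ pairs left when it first makes them poor. So at most $3\eta\#X\#Y$ pairs are ever $\eta k$-poor, and at least half of each set survives, as required.

\medskip
{\bf 3.} Let $C_2=12C_1$. Suppose $\eta\le c_1/12$ and $\eta^2k\ge1$. Step 2 and Theorem \ref{t3} turn a $(k,\eta)$-rich configuration into an $(\eta^2k,C_2\eta)$-rich one, and multiply $\#X$ by at most $C_1/(\eta k)$. Put
\[
J=\lceil(\log n)^{1/3}\rceil+1,\qquad\eta_0=c_1C_2^{-J}/12,\qquad k_0=C_1e^{J^2}\eta_0^{-2J}.
\]
If $(X,Y)$ were $(k_0,\eta_0)$-rich, we could do this $J$ times, gaining a factor $e^{-J^2}$ each time. That would leave fewer than one point.

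So, after possibly exchanging $X$ and $Y$, some $x$ has $\eta_0\#Y/2$ points of $Y$ in fibres of size less than $k_0$. It determines at least $\eta_0\#Y/(2k_0)$ distances, and $\log(k_0/\eta_0)\lesssim J^2$. $\Box$

\subsection*{5. Product formula}
Fix a configuration as in Theorem \ref{t3}. Since $c_1$ will be small, $k$ is large. We write $\E$ for the average over $(x,y)\in X\times Y$, and ``poor'' for ``$k$-poor''. All statements remain true with $X$ and $Y$ exchanged.

The coincidences among the points, among the values $F(x-y)$ and $0$, and among the directions of the $\lambda_i$ are described by polynomial equations and inequations over $\Q$. By the Nullstellensatz, we may assume that all coordinates and coefficients lie in a totally complex number field ${\bf k}$.

\begin{lemma}\label{curves}
A curve of degree $e$ contains a proportion $O_e(1/k)$ of $Y$. A line contains at most $m$ points of a fibre.
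\end{lemma}
{\bf Proof} On a line some factor of $F(x-\cdot)$ vanishes, so $F(x-\cdot)$ is not a non-zero constant there. This gives the second claim.

Now let $Z$ be an irreducible curve of degree $e$. If $F(x-\cdot)$ is a non-zero constant on $Z$, then $Z$ is not a line, and each $\lambda_i$ omits the value $\lambda_i(x)$ on $Z$. A non-constant linear function on $Z$ omits at most $e$ values, so there are at most $e^2$ such $x$, while $\#X\ge k$. For any other $x$, B\'ezout's theorem shows that at most $me\#Y/k$ points of $Z$ lie in fibres of size at least $k$. But each $y\in Y\cap Z$ lies in such a fibre for at least half of all $x$. $\Box$

\medskip
Let $|\cdot|_v$ run over the absolute values of ${\bf k}$ extending the usual ones on $\Q$. Sums over $v$ carry the weights $[{\bf k}_v:\Q_v]/[{\bf k}:\Q]$. For $z\ne0$ we have $\sum_v\log|z|_v=0$, and the height of $z$ is $h(z)=\frac12\sum_v|\log|z|_v|$. Put $\iota_v=1$ for archimedean $v$ and $\iota_v=0$ otherwise, so that $\sum_v\iota_v=1$. Define
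\[
L_{i,v}(x,y)=\log|\lambda_i(x-y)|_v,\qquad Z_v=\sum_iL_{i,v},\qquad
\Lambda_v=\iota_v+\sum_i|L_{i,v}-\E L_{i,v}|,
\]
\[
W=\sum_v\E\Lambda_v\ge1,\qquad\Theta=\sum_v\E|Z_v-\E Z_v|.
\]
Note that $Z_v=\log|F(x-y)|_v$ is constant on fibres. The next lemma says that its summands cannot cancel on average.

\begin{lemma}\label{rigid}
We have $W\lesssim\Theta$.
\end{lemma}
{\bf Proof} Let $M=\binom{m^2+2}2+2$. For points $x_1,\dots,x_M,y_1,\dots,y_M$ put $t_{\mu\nu}=F(x_\mu-y_\nu)$. Call the system of points and forms {\em admissible} if all $t_{\mu\nu}\ne0$, and neither the $x_\mu$ nor the $y_\nu$ lie on a curve of degree at most $m^2$.

\medskip
{\bf 1.} Among admissible systems, the matrix $(t_{\mu\nu})$ determines the set of numbers
\[
\rho_i=\lambda_i(x_1-y_1)/\lambda_i(x_2-y_2),\qquad1\le i\le m.
\]
Indeed, take a second admissible system, marked with primes, with the same matrix. The polynomials $F'(x'_\mu-\cdot)$ span the space of all translates $F'(x-\cdot)$. This space contains the derivatives of order $m-1$ and the constants. As the $\lambda_i'$ are not all proportional, it contains all linear forms.

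So $y=\sum_\mu c_\mu F'(x'_\mu-y)$ for some vectors $c_\mu$. The map $\phi(y)=\sum_\mu c_\mu F(x_\mu-y)$ has degree at most $m$ and sends $y_\nu$ to $y'_\nu$. Define $\psi$ with $\psi(x_\mu)=x'_\mu$ in the same way. The equation
\[
F'(\psi(x)-\phi(y))=F(x-y)
\]
holds at all $(x_\mu,y_\nu)$, hence identically. The $m$ factors on the left are non-constant, so each is a constant multiple of some $\lambda_j(x-y)$. This proves the claim.

\medskip
{\bf 2.} Rescaling a form does not change the $\rho_i$. So the points $((t_{\mu\nu}/t_{11}),\rho_i)$ arising from admissible systems form a $\Q$-constructible set with finite fibres over the matrix. At each of its points, one of finitely many defining equations is a non-zero polynomial equation for $\rho_i$. Hence
\begin{equation}\label{height}
h(\rho_i)\lesssim1+h_t,\qquad h_t=\sum_{\mu,\nu}h(t_{\mu\nu}/t_{11}).
\end{equation}
Choose the $x_\mu\in X$ and $y_\nu\in Y$ independently at random. The mean of $h_t$ is at most $M^2\Theta$. Given $x_1,x_2,y_1,y_2$, the system is admissible with probability at least $1/2$, by Lemma \ref{curves}. Averaging (\ref{height}) gives $W\lesssim1+\Theta$.

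\medskip
{\bf 3.} The matrix $(t_{\mu\nu}/t_{11})$ has rank at most $\binom{m+2}2<M$, so it lies on a fixed proper subvariety of the torus of dimension $M^2-1$. By Zhang's theorem (\cite{Zh}), the algebraic points of sufficiently small height on such a subvariety lie in finitely many torsion cosets contained in it. Thus $h_t\gtrsim1$ unless one of finitely many non-trivial equations $\prod(t_{\mu\nu}/t_{11})^{n_{\mu\nu}}=1$ holds.

None of these is an identity in the points, since the polynomials $F(x_\mu-y_\nu)$ are pairwise coprime. By Lemma \ref{curves}, applied to one point at a time, they hold with probability $O(1/k)$. So $\Theta\gtrsim1$. $\Box$

\subsubsection*{Strips}
Give the discs $D=\{z\in{\bf k}_v:|z-c|_v\le e^r\}$ the measure $dr\,dc/{\rm vol}(D)$, where $r\in\R$ and $dc$ is Haar measure. For fixed $r$, the discs containing a point $z$ have total mass one. If $\log|z-z'|_v=L$, the proportion of them containing $z'$ depends only on $r-L$, and it is
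\begin{equation}\label{disc}
0\ \mbox{ for }r<L-\iota_v,\qquad\mbox{at least }1-\iota_ve^{L-r}\ \mbox{ for }r\ge L.
\end{equation}
Integrating in $r$, for $z_1\ne z_2$ and $z_3\ne z_4$ we get
\begin{equation}\label{log}
\int\left(\one_D(z_1)\one_D(z_2)-\one_D(z_3)\one_D(z_4)\right)=\log|z_3-z_4|_v-\log|z_1-z_2|_v.
\end{equation}

Let $\Omega_v$ be the space of pairs $(i,D)$, and $\Omega$ the union of the $\Omega_v$ with the weights above. Each of its elements defines a strip $S=\lambda_i^{-1}(D)$. Put $e_x=\one_S(x)$, and let $a$, $b$, $b_B$, $a_{B^*}$ be the proportions of $X$, $Y$, $B$, $B^*$ lying in $S$. Then $\E e_xe_y=ab$ and $\E b_B=b$.

For $z\in X\cup Y$, let $H_v(z)$ be $\E\Lambda_v$ plus the average of $\Lambda_v$ over the pairs containing $z$. Let $H=\sum_vH_v$. Writing $x-y=(x-y')-(x'-y')+(x'-y)$ and averaging over $x',y'$ gives
\begin{equation}\label{upper}
L_{i,v}(x,y)-\E L_{i,v}\le H_v(x)+H_v(y).
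\end{equation}
The left side sums to zero over $v$, so $\sum_v\Lambda_v(x,y)\lesssim H(x)+H(y)$. Also, by (\ref{disc}),
\[
\int_{\Omega_v}e_xe_y(1-e_{y'})\lesssim\Lambda_v(x,y)+\Lambda_v(x,y').
\]
Since $1-ab\le(1-a)+(1-b)$, it follows that $\int_\Omega e_xe_y(1-ab)\lesssim H(x)+H(y)$. Averaging, and using uniform richness, we obtain
\begin{equation}\label{total}
\int_\Omega ab(1-ab)\lesssim W,
\end{equation}
\begin{equation}\label{poor}
\E\,\one_{\rm poor}\Big(H(x)+\sum_v\Lambda_v(x,y)+\int_\Omega e_xe_y(1-ab)\Big)\lesssim\eta W.
\end{equation}

We now show that a small strip through $x$ and $y$ usually contains a fair share of the fibre.

\begin{lemma}\label{tail}
For $0<\theta\le1/4$,
\[
\E\int_\Omega e_xe_y\one(a\le\theta,\ b_B\le\theta)\lesssim\theta W.
\]
\end{lemma}
{\bf Proof} Fix $v,i$, and write $L_j$ for $L_{j,v}$. Let $r_B$ be the least $r$ such that $L_i(x,z)\le r$ for a proportion at least $2\theta$ of $z\in B$. Let $r_y$ be the least $r$ such that $L_i(z,y)\le r$ for a proportion at least $2\theta$ of $z\in X$. We distinguish three ranges of radii $e^r$.

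\medskip
{\bf 1.} Let $r\ge r_B-\iota_v$. A strip with $b_B\le\theta$ misses at least half of the points $z\in B$ with $L_i(x,z)\le r_B$. By (\ref{disc}) and Markov's inequality, such strips through $x$ have measure at most $3\iota_v$. The average of $e_y$ over $y\in B$ is $b_B$, so they contribute at most $3\theta\iota_v$.

\medskip
{\bf 2.} Let $r_y-\iota_v\le r<r_B-\iota_v$. In the same way, the strips through $y$ with $a\le\theta$ have measure at most $3\iota_v$. They contain $x$ only if $L_i(x,y)<r_B$, which has probability at most $2\theta$. They contribute at most $6\theta\iota_v$.

\medskip
{\bf 3.} The remaining strips contribute only on the event $G$ that $L_i(x,y)<\min(r_B,r_y)$, and then have measure at most $r_B-L_i(x,y)$. As $Z_v$ is constant on the fibre, at least half of the points $z\in B$ satisfy
\[
r_B-L_i(x,y)\le L_i(x,z)-L_i(x,y)=\sum_{j\ne i}\left(L_j(x,y)-L_j(x,z)\right).
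\]
By (\ref{upper}),
\[
r_B-L_i(x,y)\le mH_v(x)+mH_v(y)+\frac2{\#B}\sum_{z\in B}\Lambda_v(x,z).
\]
Each term depends only on $(x,B)$ or only on $y$. Conditionally on either, $G$ has probability at most $2\theta$. So this range contributes $\lesssim\theta\,\E\Lambda_v$. Now sum over $v$ and $i$. $\Box$

\medskip
Let $R$ be a large constant, on which the implied constants in the next lemma do not depend. Put
\[
\Omega_0=\{\max(a,b)\le R/k\},\qquad\Omega_1=\Omega\setminus\Omega_0,\qquad
w=\int_{\Omega_0}ab,\qquad V=w+W/R,
\]
and let $\chi=\one(\#B\ge k)$.

\begin{lemma}\label{var}
We have
\[
\int_{\Omega_1}(a-b)^2+\E\,\chi\int_{\Omega_1}(b_B-b)^2\lesssim V.
\]
\end{lemma}
{\bf Proof} Fix $i$, and let $B$ be either $Y$ or a fibre with at least $k$ points. Let $\alpha,\beta$ be the images under $\lambda_i$ of the uniform probability measures on $X,B$. They have disjoint supports, and atoms of mass $O(1/k)$ by Lemma \ref{curves}.

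In the signed measure $(\beta-\alpha)\otimes(\beta-\alpha)$, replace each diagonal term $\delta_z\otimes\delta_z$ by $\delta_z\otimes\alpha$ if $z$ is an atom of $\beta$, and by $\delta_z\otimes\beta$ otherwise, keeping its coefficient. The result has total mass zero and no mass on the diagonal. Let $\Phi$ be its value on $D\times D$. By (\ref{log}) and the product formula, the integral of $\Phi$ over all $v$ and $D$ vanishes. Moreover
\[
\Phi\ge-2ab_B,\qquad\Phi\ge(b_B-a)^2-\frac Ck\left(b_B(1-a)+a(1-b_B)\right).
\]
Use the first bound on $\Omega_0$ and the second on $\Omega_1$, and sum over $i$:
\begin{equation}\label{varB}
\int_{\Omega_1}(b_B-a)^2\le2\int_{\Omega_0}ab_B+\frac Ck\int_{\Omega_1}\left(b_B(1-a)+a(1-b_B)\right).
\end{equation}
These integrals are finite, since for large $R$ each disc in $\Omega_1$ contains at least two projected points. On $\Omega_1$ we have
\[
b(1-a)+a(1-b)\le\frac{8k}R\left((a-b)^2+ab(1-ab)\right),
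\]
as one sees by treating separately the cases where $\min(a,b)$ is below or above $\frac12\max(a,b)$.

For large $R$, (\ref{total}) and (\ref{varB}) with $B=Y$ now give $\int_{\Omega_1}(a-b)^2\lesssim V$. The right side of (\ref{varB}) is non-negative and affine in $b_B$. Averaging over fibres therefore gives $\E\chi\int_{\Omega_1}(b_B-a)^2\lesssim V$. $\Box$

\subsection*{6. Proof of Theorem \ref{t3}}
The main task is to show that the small strips carry a fixed share of the height, that is, $w\gtrsim W$. Let $\theta$ be a small constant. We choose $\theta$ first, then $R$, then $c_1$, so we may assume $\eta\le\theta$ and $R/k\le\theta/3$. Put
\[
\Omega^-=\{ab\le\theta^2/8\}\supset\Omega_0,\qquad\Omega^+=\Omega\setminus\Omega^-.
\]
By (\ref{total}), $\int_{\Omega^+}(1-ab)\lesssim\theta^{-2}W$.

\medskip
{\bf 1.} We first show that
\begin{equation}\label{minus}
\int_{\Omega^-}ab\lesssim\theta W+V/\theta.
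\end{equation}
The set $\Omega_0$ contributes $w$. On the part of $\Omega^-$ where $\max(a,b)>\theta/2$, we have $ab\le2(a-b)^2$, and Lemma \ref{var} applies. On the rest write $ab=\E e_xe_y$. The poor pairs contribute $\lesssim\eta W$ by (\ref{poor}), and those with $b_B\le\theta$ contribute $\lesssim\theta W$ by Lemma \ref{tail}. The others are covered by Lemma \ref{var}, since $b\le\theta/2$ gives
\[
\E\,\chi e_y\one(b_B>\theta)=\E\,\chi b_B\one(b_B>\theta)\le\frac4\theta\,\E\,\chi(b_B-b)^2.
\]

{\bf 2.} Let $\delta=\theta^3$. We next bound the effect of strips containing almost the whole fibre:
\begin{equation}\label{plus}
\E\int_{\Omega^+}e_x(1-e_y)\one(1-b_B\le\delta)\lesssim\theta W+V/\theta.
\end{equation}
Fix $v,i$. Let $s_B$ be the largest $r$ such that $L_{i,v}(x,z)\ge r$ for a proportion at least $2\delta$ of $z\in B$. Only radii $e^r$ with $r\ge s_B-\iota_v$ occur in (\ref{plus}). By (\ref{disc}), the pairs with $L_{i,v}(x,y)\le s_B$ contribute at most
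\[
\iota_v\int_{s_B-1}^\infty\min(\delta,e^{s_B-r})\,dr\lesssim\iota_v\sqrt\delta.
\]
The complementary event $G$ has probability at most $2\delta$ given $(x,B)$. On it we bound the integral by $O_v$, where
\[
O_v(x,y)=\int_{\Omega_v\cap\Omega^+}(1-e_xe_y),\qquad N_v(x,y)=\int_{\Omega_v\cap\Omega^-}e_xe_y.
\]
By (\ref{log}), $O_v-N_v$ differs from $Z_v$ by a constant. Hence $O_v(x,y)\le N_v(x,y)+O_v(x,z)$ for every $z\in B$. Averaging over $z$ gives
\[
\E\,\one_GO_v\le\E N_v+2\delta\,\E O_v.
\]
The sum over $v$ is at most $\int_{\Omega^-}ab+O(\delta\theta^{-2}W)$, and (\ref{plus}) follows from (\ref{minus}).

\medskip
{\bf 3.} Let $\E_y$ denote the average over $y$ alone. Since $Z_v$ is constant on fibres, (\ref{log}) gives
\[
Z_v-\E_yZ_v=\int_{\Omega_v}e_x(b-b_B).
\]
This has mean zero, so its mean absolute value is twice the mean of its positive part. By (\ref{poor}),
\[
\sum_v\E|Z_v-\E_yZ_v|\lesssim\eta W+\E\,\chi\int_\Omega e_x(b-b_B)_+.
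\]
On $\Omega^-$ use $(b-b_B)_+\le b$ and (\ref{minus}). On $\Omega^+$ use
\[
(b-b_B)_+\le(1-b_B)\one(1-b_B\le\delta)+\delta(1-b_B)+\delta^{-2}(b-b_B)^2,
\]
and bound the three terms by (\ref{plus}), (\ref{total}) and Lemma \ref{var} respectively. The total is $\lesssim\theta W+\theta^{-6}V$. The same holds with $X$ and $Y$ exchanged, and
\[
Z_v-\E Z_v=(Z_v-\E_yZ_v)+\E_y(Z_v-\E_xZ_v).
\]
Lemma \ref{rigid} therefore yields
\[
W\lesssim\Theta\lesssim\theta W+\theta^{-6}(w+W/R),
\]
with constants independent of $\theta$ and $R$. Taking $\theta$ small and then $R$ large gives $w\gtrsim W$.

\medskip
{\bf 4.} Call a pair of $X\times Y$ lying in a strip {\em bad} if it is poor, or $b_B\le R\eta$, or $a_{B^*}\le R\eta$. On $\Omega_0$ we have $a,b\le R/k\le R\eta\le1/4$. So (\ref{poor}) and Lemma \ref{tail}, with $R\eta$ in place of $\theta$, give
\[
\int_{\Omega_0}\E\,e_xe_y\one_{\rm bad}\lesssim\eta W\lesssim\eta\int_{\Omega_0}ab.
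\]
Hence there is a strip $S$ in $\Omega_0$, with $ab>0$, in which the proportion of bad pairs is $O(\eta)$. For each of its other pairs, both fibres have at least $\eta k$ points in $S$. Take $X'=X\cap S$ and $Y'=Y\cap S$. Since $a\le R/k$, this proves Theorem \ref{t3}, and with it Theorem \ref{t2}. $\Box$

\begin{thebibliography}{BKW}
\bibitem[ABS]{ABS} N. Alon, M. Buci\'c and L. Sauermann, {\em Unit and distinct distances in typical norms}, Geom. Funct. Anal. {\bf35} (2025).
\bibitem[BKW]{BKW} M. Bays, J. Kirby and A. J. Wilkie, {\em A Schanuel property for exponentially transcendental powers}, Bull. London Math. Soc. {\bf42} (2010).
\bibitem[CPS]{CPS} A. Chernikov, Y. Peterzil and S. Starchenko, {\em Model-theoretic Elekes--Szab\'o for stable and o-minimal hypergraphs}, Duke Math. J. {\bf173} (2024).
\bibitem[Er]{Er} P. Erd\H os, {\em On sets of distances of $n$ points}, Amer. Math. Monthly {\bf53} (1946).
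\bibitem[ESS]{ESS} J.-H. Evertse, H. P. Schlickewei and W. M. Schmidt, {\em Linear equations in variables which lie in a multiplicative group}, Ann. of Math. {\bf155} (2002).
\bibitem[Ga]{Ga} J. Garibaldi, {\em Erd\H os distance problem for convex metrics}, Ph.D. thesis, UCLA, 2004.
\bibitem[GS]{GS} D. Grynkiewicz and O. Serra, {\em Properties of two-dimensional sets with small sumset}, J. Combin. Theory Ser. A {\bf117} (2010).
\bibitem[GK]{GK} L. Guth and N. H. Katz, {\em On the Erd\H os distinct distances problem in the plane}, Ann. of Math. {\bf181} (2015).
\bibitem[IR]{IR} A. Iosevich and M. Rudnev, {\em Endpoint bounds for the non-isotropic Falconer distance problem associated with lattice-like sets}, arXiv preprint, 2004.
\bibitem[MS]{MS} L. MacArthur and A. Sheffer, {\em Distinct distances under well-behaved norms}, arXiv:2611.29686.
\bibitem[O1]{O1} OpenAI, {\em The higher-dimensional Erd\H os distinct-distances conjecture}, preprint, 2026, github.com/openai/math.
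\bibitem[O2]{O2} OpenAI, {\em The weak pinned planar distance theorem}, ibid.
\bibitem[O3]{O3} OpenAI, {\em The Falconer distance conjecture in all dimensions}, ibid.
\bibitem[Po]{Po} Polymath REU, {\em Distinct distances with $\ell_p$ metrics}, Comput. Geom. {\bf100} (2022).
\bibitem[TV]{TV} T. Tao and V. Vu, {\em Additive Combinatorics}, Cambridge University Press, 2006.
\bibitem[TYZ]{TYZ} J. Tidor, H.-H. H. Yu and D. Zakharov, {\em The Erd\H os distinct distances problem in $\R^3$}, arXiv:2608.14454.
\bibitem[Zh]{Zh} S. Zhang, {\em Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. {\bf8} (1995).
\bibitem[Zi]{Zi} B. Zilber, {\em Exponential sums equations and the Schanuel conjecture}, J. London Math. Soc. {\bf65} (2002).
\end{thebibliography}
\end{document}
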